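\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Frob}{\mathrm{Frob}}
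\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\N}{\mathrm{N}}

\begin{document}

\title[Theta classes and dihedral representations]{Theta classes and dihedral Galois representations over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the dihedral case of Serre's modularity conjecture over every number field $F$ and for every prime $p$, in its quaternionic form. That is, every odd irreducible mod $p$ representation induced from a quadratic extension of $F$ occurs in the mod $p$ cohomology of $D_{p,\infty}\otimes F$. This is the cohomology of $\GL_2$ when $F$ is totally imaginary with even local degrees at $p$. The classes are obtained by reducing an algebraic form of the Kudla--Millson theta series at a supersingular point. To detect them, we prove a non-vanishing theorem for toric periods twisted by ring class characters of an arbitrary quadratic extension.
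\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%--------------------------------------------------------
\section{Introduction}

In a closed arithmetic hyperbolic $3$-fold $M$, linking numbers taken modulo $\Z$ define a perfect pairing on the torsion of $H_1(M,\Z)$. Christensen \cite{Chr} raises the question of what arithmetic information the linking numbers of geodesics contain. Using the Kudla--Millson theta series \cite{KM}, he shows that for geodesics of real trace they generate non-holomorphic Siegel modular forms. For the fractional parts there is a conjectural answer, namely Serre's modularity conjecture over number fields \cite{Fig,AS,CV}. It predicts that every odd irreducible $2$-dimensional mod $p$ Galois representation can be read off from the action of Hecke operators on mod $p$ homology.

In this paper we prove this for dihedral representations. We work over an arbitrary number field, so that products of hyperbolic $3$-spaces take the place of a single one. The classes come from indefinite theta series, and they are detected by geodesics of real trace and their higher-dimensional analogues.

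\subsection{Dihedral representations}

Let $F$ be a number field with $r_2$ complex places and adele ring $\A$, and let $p$ be a prime. Let $D$ be the quaternion algebra over $\Q$ ramified at $p$ and $\infty$, and let $B=D\otimes F$. Thus $B$ is ramified at the real places and at the places above $p$ of odd local degree. For a compact open subgroup $K\subset(B\otimes\A_f)^\times$ we consider
\[
 Y_K=B^\times\backslash (B\otimes\A)^\times/K_\infty K,
\]
where $K_\infty$ is a maximal compact subgroup at infinity. The Hecke operators $T_v$ and $S_v$ act on its cohomology for almost all $v$. We say that a class $c\in H^i(Y_K,R)$ is \emph{attached} to $\rho:\Gal(\overline F/F)\to\GL_2(R)$ if
\begin{equation}\label{att}
 T_vc=\tr\rho(\Frob_v)\,c,\qquad \N v\cdot S_vc=\det\rho(\Frob_v)\,c
\end{equation}
for all $v$ outside a finite set. We call $\rho$ \emph{odd} if every complex conjugation has determinant $-1$. We call it \emph{dihedral} if it is irreducible and induced from a character of a quadratic extension $E/F$.

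A dihedral Artin representation corresponds to a theta series of weight one, which is not cohomological. Over a totally real field this causes no trouble, since one can multiply by a Hasse invariant or restrict to the supersingular locus \cite{Se}. If $E$ is generated over $F$ by the square root of a totally negative number, one can pass to theta series of regular weight. For other pairs $(F,E)$ neither argument is available. Over imaginary quadratic fields there is numerical evidence \cite{Fig,To}. Over CM fields there are results for representations with values in $\GL_2(\mathbb F_p)$, $p\le5$ \cite{AKT}.

\subsection{Main results}

\begin{theorem}\label{thm:A}
Let $F$ be any number field and $p$ any prime. Let $\bar\rho:\Gal(\overline F/F)\to\GL_2(\Fp)$ be continuous, odd and dihedral. Then for some $K$ there is a nonzero class in $H^{r_2}(Y_K,\Fp)$ attached to $\bar\rho$.

In particular, if $F$ is totally imaginary and $[F_v:\Q_p]$ is even for all $v\mid p$, then $\bar\rho$ occurs in the mod $p$ cohomology of $\GL_2$ over $F$.
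\end{theorem}

\begin{remark}
This is the weak form of the conjecture: we do not determine the level or the weight. When $B$ is not split, we do not prove that $\bar\rho$ also occurs for $\GL_2$. That would follow from a Jacquet--Langlands correspondence for torsion classes as conjectured in \cite{CV}.
\end{remark}

Theorem \ref{thm:A} is deduced from a $p$-adic statement. Let $k$ be an imaginary quadratic field in which $p$ is inert, with $k\not\subset E$. Then $Fk$ embeds in $B$, and its norm-one units have rank $r_2$. A subgroup $U_k$ of finite index in these units defines a flat $r_2$-dimensional torus in $Y_K$, when $U_k\subset K$. We denote its homology class by $[U_k]$. For $F$ imaginary quadratic, this is a hyperbolic geodesic in the sense of \cite{Chr}.

\begin{theorem}\label{thm:B}
Let $\rho$ be an odd dihedral Artin representation. There exist a complete discrete valuation ring $\cO\supset\Z_p$ over which $\rho$ is defined, a tame level $K^p$, a group $U_k$, and a nonzero $\vartheta\in\cO$ with the following property. For every $n$ there are a level $K_p$ and a class $c_n\in H^{r_2}(Y_{K^pK_p},\cO/p^n)$ which satisfies \eqref{att} outside a finite set independent of $n$, and for which
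\[
 \langle c_n,[U_k]\rangle\equiv\vartheta \bmod p^n.
\]
\end{theorem}

Consequently $\rho$ defines a characteristic zero point of the Hecke algebra of completed cohomology, although the corresponding automorphic form is not cohomological.

\begin{remark}\label{rem:lk}
Suppose that $r_2=1$ and that $B$ is a division algebra. For $K$ neat, $M=Y_K/F_\infty^\times$ is a closed hyperbolic $3$-fold, possibly disconnected. The fibres of $Y_K\to M$ contribute only reducible systems of eigenvalues to $H^1$. Hence Theorem \ref{thm:A} gives a class in $H^1(M,\Fp)$. Unless its eigenvalues lift to characteristic zero on $M$, its Bockstein is dual to a nonzero $z\in H_1(M,\Z)[p]\otimes\Fp$. The linking pairing then satisfies
\[
 \Lk(z,T_vz')=\tr\bar\rho(\Frob_v)\Lk(z,z')
\]
for all torsion classes $z'$.
\end{remark}

That $\vartheta\ne0$ is a consequence of our third result, which is purely analytic.

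\begin{theorem}\label{thm:C}
Let $F'\subset M_2(F)$ be a quadratic field extension of $F$, and let $T=F'^\times/F^\times$. Let $\pi$ be a cuspidal representation of $\GL_2(\A)$ which is tempered at all places and induced from unitary characters at the archimedean places. Let $\beta$ be a unitary Hecke character of $F'$ whose restriction to $\A^\times$ is the central character of $\pi$. Then there are $\varphi\in\pi$ and a finite order character $\xi$ of $T(F)\backslash T(\A)/T(F_\infty)$ such that
\[
 \int_{T(F)\backslash T(\A)}\varphi(t)\beta^{-1}(t)\xi(t)\,dt\neq0.
\]
\end{theorem}

By Waldspurger's theorem \cite{Wa}, it follows that $L(\frac12,\pi_{F'}\otimes\beta^{-1}\xi)\neq0$. This is an anticyclotomic analogue of a theorem of Rohrlich \cite{Ro}. The extension $F'$ is fixed and may have relative units of any rank. For results in which $F'$ varies, see \cite{BT,CN}.

\subsection{Ideas of proof}

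Let $\cE$ be an elliptic curve with complex multiplication by $k$. The norm form of $E$ defines a line bundle on $A=\cE\otimes\cO_E$. It is not ample, and its cohomology lies in a single degree $q$. Restricting to the origin gives a class $\Theta$ in the degree $q$ cohomology of any group of automorphisms of the bundle. This algebraic form of the Kudla--Millson class is due to Kallal and Venkatesh; see \cite{Ka}. Similar constructions for the Poincar\'e bundle appear in \cite{KS}.

In characteristic zero, we evaluate $\Theta$ on the units of $Fk$ and $E$. The value $\vartheta$ is a toric period of the weight one theta series. Modulo $p^n$ the curve $\cE$ acquires an order of $D$ as its endomorphism ring, as in \cite{Gr,Se}. Thus $\Theta$ extends to an arithmetic subgroup of $B^\times$. The extension is a Hecke eigenclass because the cohomology of the bundle carries the Weil representation, and it is nonzero as soon as $p^n\nmid\vartheta$. In particular, no non-vanishing modulo $p$ is needed.

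The difficulty for a general field is to prove $\vartheta\neq0$. The flat tori have dimension $r_2$ and are typically very large. Following Rohrlich, we choose a level modulo which the units generate an extremely small group. The primes come from the method of Prachar, as developed in \cite{APR,AGP}. We then construct a form $\varphi$ which is small except high in the cusps, where a single Fourier coefficient dominates. The upper bound combines the spectral gap, in the spirit of \cite{Ve}, with a Margulis function \cite{EM}. The cusps visited by the torus lie in a group whose rank we can bound, and Parseval's identity shows that their contributions cannot always cancel.

We prove Theorem \ref{thm:C} in Section \ref{sec:per}, construct $\Theta$ in Section \ref{sec:theta}, and prove Theorems \ref{thm:A} and \ref{thm:B} in Section \ref{sec:eig}.

%--------------------------------------------------------
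\section{Toric periods}\label{sec:per}

In this section we prove Theorem \ref{thm:C}. Implied constants may depend on $F'$, $\pi$, $\beta$ and the choices made in Subsection \ref{sec:hts}, but not on the large integer $L$ introduced afterwards.

\subsection{Heights and Whittaker functions}\label{sec:hts}

Let $d=[F:\Q]$, $n(x)=(\begin{smallmatrix}1&x\\&1\end{smallmatrix})$ and $a(y)=\diag(y,1)$. Write $g\in\GL_2(F_v)$ as $n(x)a(y)\kappa z$, with $\kappa$ in the standard maximal compact subgroup and $z$ central, and let $h_v(g)=|y|_v$. Let $h=\prod_v h_v$ and $\Ht(g)=\max_{\gamma\in\GL_2(F)}h(\gamma g)$. By reduction theory $\Ht\gg1$, and
\begin{equation}\label{uniq}
 h(g)h(\gamma g)\le1\qquad\text{if $\gamma\in\GL_2(F)$ is not upper triangular.}
\end{equation}
Since $T(F)$ acts simply transitively on $\mathbb P^1(F)$, the maximum may be taken over $\gamma\in T(F)$.

We identify $T$ with the norm-one torus of $F'$ by $z\mapsto z/\bar z$, and we write $T_\infty=T(F_\infty)$. If $v$ splits in $F'$, then $T(F_v)\cong F_v^\times$ and we let $H_v(t)=\max(|t|_v,|t|_v^{-1})$. Otherwise we let $H_v=1$. Let $H=\prod_vH_v=H_\infty H_f$. On $T(F)\subset F'$ this is the Weil height. We have $h(t)\asymp H(t)^{-1}$ on $T(\A)$.

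Since $\pi$ is tempered, its smooth Whittaker functions satisfy
\begin{equation}\label{whit}
 W_v(n(x)a(y)\kappa)\ll_A\min(|y|_v^{1/3},|y|_v^{-A})\qquad\text{for all }A>0.
\end{equation}

\begin{lemma}\label{lem:arch}
There are a nontrivial character $\psi$ of $\A/F$ and a smooth function $W_\infty$ in the $\psi$-Whittaker model of $\pi_\infty$ such that $I:=\int_{T_\infty}W_\infty(t)\beta^{-1}(t)\,dt\ne0$.
\end{lemma}
\begin{proof}
The group $T_\infty$ has a free open orbit on $\mathbb P^1(F_\infty)$. A suitable vector $f$ in the induced model, compactly supported on this orbit, satisfies $\int_{T_\infty}\langle\pi(t)f,f\rangle\beta^{-1}(t)\,dt\neq0$. Write the inner product as $\int W_f(a(y)t)\overline{W_f(a(y))}\,d^\times y$. The double integral converges absolutely by \eqref{whit}. Hence $\int_{T_\infty}W_f(a(y)t)\beta^{-1}(t)\,dt\neq0$ for some $y$. By continuity we may take $y\in F^\times$, and we rescale $\psi$ by $y$.
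\end{proof}

Let $S$ be a finite set of places containing the archimedean ones and those with $\N v<64$. We take it so large that for $v\notin S$ all the data are unramified, $\cO_{F'}$ lies in $M_2(\cO_v)$, and $(0,1)$ generates $\cO_v^2$ over $\cO_{F'}\otimes\cO_v$. For such $v$, every $t\in T(F_v)$ has an Iwasawa decomposition with $x\in\cO_v$ and $|y|_v=H_v(t)^{-1}$. For $v\in S$ the coordinate $x$ stays bounded.

At each finite place choose $W_v$ with $W_v(1)=1$, spherical if $v\notin S$. Let $\varphi_0(g)=\sum_{n\in F^\times}W(a(n)g)$, where $W=W_\infty\prod W_v$. The function $w_v=W_v\beta_v^{-1}$ is defined on $T(F_v)$, and
\begin{equation}\label{wb}
 |w_v(t)|\le C_vH_v(t)^{-1/3},\qquad C_v=1\ \text{ for }v\notin S.
\end{equation}
Here we used $(j+1)\N v^{-j/2}\le\N v^{-j/3}$. Let $w=\prod_{v<\infty}w_v$.

Choose compact open subgroups $T_v^0\subset T(F_v)$, maximal for $v\notin S$, which fix $W_v$ under the action $\pi_v\beta_v^{-1}$. For a finite set $\Sigma$ of places, let $\cI_\Sigma$ be the product of the groups $T(F_v)/T_v^0$ over the finite places in $\Sigma$. It is finitely generated and $w$ is summable on it. We may therefore fix $m$ such that
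\begin{equation}\label{mdef}
 \sum_{t\in(\cI_S)^m,\ t\neq1}|w(t)|\le\tfrac12,
\end{equation}
where $(\cI_S)^m$ is the group of $m$th powers. We also fix an integer $m_0$ such that $W_v(a(y)t)=W_v(t)$ for all finite $v$, all $t\in T(F_v)$, and all $y\in\cO_v^\times$ with $y\equiv1\bmod m_0$.

Finally, let $U\subset U_S\subset T(F)$ be the groups of units and of $S$-units, and let $r$ be the rank of $U$. For a rational prime $\ell$, the notation $\alpha\equiv1\bmod\ell$ means that $\alpha$ is congruent to $1$ modulo every prime of $F'$ above $\ell$.

\subsection{Auxiliary primes}

\begin{lemma}\label{lem:cheb}
There are a finite Galois extension $F_2/\Q$ and distinct conjugacy classes $\mathcal C_1,\dots,\mathcal C_s$ in its Galois group with the following properties. Primes with Frobenius in these classes split completely in $F'(\mu_{m_0})$. An element of $U_S$ which is congruent to $1$ modulo one large prime from each class is an $m$th power in $U_S$.
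\end{lemma}
\begin{proof}
We follow Chevalley \cite{Ch}. Let $F_1$ be the Galois closure of $F'(\mu_{4m_0})$. The saturation of $U_S$ in $F_1^\times$ is finitely generated, so there is $m'$ with $U_S\cap(F_1^\times)^{m'}\subset U_S^m$. Let $F_2$ be the Galois closure of $F_1(\mu_{m'},U_S^{1/m'})$, and take all the classes contained in $\Gal(F_2/F_1)$. An element as in the statement is an $m'$th power at almost all degree one primes of $F_1$. As $\sqrt{-1}\in F_1$, it is an $m'$th power in $F_1$ by the Grunwald--Wang theorem.
\end{proof}

\begin{lemma}\label{lem:apr}
There are arbitrarily large integers $L$, divisible by any given integer, with the following property. Let $\Omega=\lfloor\exp((\log L)^{9/10})\rfloor$. For each $i$ there is a set $P_i$ of $\Omega$ primes with Frobenius in $\mathcal C_i$ such that
\[
 \ell-1\mid L,\qquad \ell>\Omega^4,\qquad \ell/\ell'\le1+\Omega^{-2}\qquad(\ell,\ell'\in P_i).
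\]
\end{lemma}
\begin{proof}
Let $Q$ be the product of the primes up to $z$ which are unramified in $F_2$, and let $\nu$ be their number. Fix $g\in\mathcal C_i$. We apply \cite[Theorem 1.4]{TZ} to $F_2(\mu_Q)$ and the abelian subgroup $\langle g\rangle\times(\Z/Q)^\times$. It gives a constant $C_1$ such that, for $y\ge x:=Q^{C_1}$, the number of primes $\ell\le y$ with Frobenius in $\mathcal C_i$ and $\ell\equiv b\bmod Q$ is
\[
 \asymp\bigl(\Li(y)-\chi_1(g,b)\Li(y^{\beta_1})\bigr)/\phi(Q).
\]
Here $\chi_1$ is the real character with an exceptional zero $\beta_1$, and this term is absent if there is none.

If $\chi_1$ is trivial on $(\Z/Q)^\times$, it is one of finitely many characters and $\beta_1$ is bounded away from $1$. Otherwise it is nontrivial on $(\Z/q_1)^\times$ for some prime $q_1\mid Q$. In that case, for $e\mid Q/q_1$, half of the classes $b\equiv1\bmod e$ have $\chi_1(g,b)=-1$.

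In all cases, for at least $2^{\nu-1}$ divisors $e$ of $Q$ there are $\gg x/\log x$ integers $f\le x$ such that $ef+1$ is a prime in $\mathcal C_i$. Some value $f_i$ therefore works for $\gg2^\nu/\log x$ divisors $e$. Let $L$ be $Qf_1\cdots f_s$ times the given integer. Then $\log L\asymp z$, and $2^\nu/\log x$ exceeds every fixed power of $\Omega$. Discard the primes up to $\Omega^4$. The rest lie in $O(\Omega^2\log L)$ intervals of ratio $1+\Omega^{-2}$, and one of these intervals contains $\Omega$ of them.
\end{proof}

Let $P=\bigcup P_i$ and $U_L=U^L$. We take $L$ divisible enough that $U_L$ is torsion-free and contained in every $T_v^0$. Its elements are congruent to $1$ modulo every $\ell\in P$. Both the index $[U:U_L]$ and the volume of $T_\infty/U_L$ are $O(L^r)$.

Let $X=L^C$, where $C$ is a large constant. We call $\alpha\in T(F)$ \emph{small} if $H_f(\alpha)\le X^2$.

\begin{lemma}\label{lem:N}
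For $L$ large there are coprime squarefree products $N_1,N_2$ of primes in $P$, each with at least $\Omega/4$ factors from every $P_i$, such that the following hold with $N=N_1N_2$.
\begin{enumerate}[label=(\alph*),font=\upshape]
\item $n_0:=N_2/N_1=1+O(1/\Omega)$.
\item A small $\alpha$ which is not congruent to $1$ modulo $N$ fails to be so modulo at least $(\log L)^2/4$ prime factors of $N_2$.
\item Let $\Lambda$ be the group generated by the small $\alpha\equiv1\bmod N$. Let $\Sigma$ consist of $S$ and the places at which some element of $\Lambda$ is not a unit. Then $|\Sigma|\ll(\log L)^{11/10}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first make an observation.

$(\ast)$ \emph{The elements with $H_f\le e^{\Omega/10}$ which are congruent to $1$ modulo a given set of $\Omega/4$ primes of $P$ form $O(L^r)$ classes modulo $U_L$.}

Indeed, cover $T_\infty/U_L$ by $O(L^r)$ translates of a fixed compact set. If two of the elements lie in the same translate, then their quotient is, modulo $U_L$, an element $\alpha$ with $H(\alpha)\ll e^{\Omega/5}$. If $\alpha\neq1$, the product formula for $\alpha-1$ gives $H(\alpha)\gg\Omega^\Omega$. Hence $\alpha=1$.

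Let $J=(\log L)^2$ and $Z(\alpha)=\{\ell\in P:\alpha\not\equiv1\bmod\ell\}$. Choose small elements $\alpha_1,\alpha_2,\dots$ for as long as possible, subject to
\[
 0<\Bigl|Z(\alpha_j)\setminus\bigcup_{i<j}Z(\alpha_i)\Bigr|\le J.
\]
The $2^j$ subproducts of $\alpha_1,\dots,\alpha_j$ are distinct modulo $U_L$. To see this, take the last index at which two of them differ and reduce modulo a prime which is new at that step. For $j\le J$, observation $(\ast)$ applies to them and gives $j\ll\log L$. So the process stops before step $J$. Let $P'=P\setminus\bigcup Z(\alpha_i)$. We have removed at most $J^2$ primes, and for every small $\alpha$ the set $Z(\alpha)\cap P'$ is either empty or has more than $J$ elements.

Put each prime of $P'$ into $N_2$ independently with probability $1/3$. There are $L^{O(1)}$ small elements modulo $U_L$. By Chernoff's bound, with probability tending to $1$ every nonempty $Z(\alpha)\cap P'$ contains $J/4$ factors of $N_2$, and each $P_i$ contributes between $\Omega/4$ and $2\Omega/5$ factors. Fix such an $N_2$. Form $N_1$ from the remaining primes of $P'$, using as many from each $P_i$ as in $N_2$. This gives (a) and (b).

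For (c), suppose that $j\le J$ small elements congruent to $1$ modulo $N$ are independent modulo $U$. Observation $(\ast)$ applies to their products with exponents in $[0,\Omega^{1/2})$. It gives $\Omega^{j/2}\ll L^r$, that is, $j\ll(\log L)^{1/10}$. A maximal independent family is therefore of this size, and each member is a non-unit at $O(\log L)$ places.
\end{proof}

By (c) we have $\sum_{v\in\Sigma,\,v<\infty}\N v^{-1/4}\ll|\Sigma|^{3/4}=o(\log L)$. Hence
\begin{equation}\label{sumH}
 \sum_{t\in\cI_\Sigma}H(t)^{-1/4}=L^{o(1)}.
\end{equation}
Let $\bar\Lambda$ be the image of $\Lambda$ in $\cI_\Sigma$, and let $\mathcal F(t)=\sum_{\lambda\in\bar\Lambda}w(\lambda t)$. This will be our main term.

\begin{lemma}\label{lem:pars}
There is $t_0\in\cI_\Sigma$ with $H(t_0)\le L$ and $|\mathcal F(t_0)|\ge L^{-o(1)}$.
\end{lemma}
\begin{proof}
By Parseval's identity
\[
 \sum_{t\in\cI_\Sigma/\bar\Lambda}|\mathcal F(t)|^2=\int_{\bar\Lambda^\perp}|\widehat w_S|^2\prod_{v\in\Sigma\setminus S}|\widehat w_v|^2 ,
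\]
where $w_S$ is the restriction of $w$ to $\cI_S$ and the measure is the Haar probability measure. For $v\notin S$, \eqref{wb} gives $|\widehat w_v|\ge1-3\N v^{-1/3}\geq\frac14$. So the product is at least $L^{-o(1)}$ at every point.

The measure pushes forward to the Haar probability measure on the annihilator of $\bar\Lambda\cap\cI_S$. By Lemma \ref{lem:cheb}, $\bar\Lambda\cap\cI_S\subset(\cI_S)^m$. Hence by \eqref{mdef}
\[
 \int|\widehat w_S|^2\ge\Bigl|\int\widehat w_S\Bigr|^2=\Bigl|\sum_{\lambda\in\bar\Lambda\cap\cI_S}w(\lambda)\Bigr|^2\ge\tfrac14 .
\]
Thus $\sum|\mathcal F|^2\ge L^{-o(1)}$. On the other hand $\sum|\mathcal F|\le L^{o(1)}$ by \eqref{wb} and \eqref{sumH}, so $\max|\mathcal F|\ge L^{-o(1)}$. The same two estimates give $|\mathcal F|\le L^{-1/12+o(1)}$ on every coset with no representative of height at most $L$.
\end{proof}

\subsection{The form $\varphi$}

For $v\mid\ell\mid N_1$ define the operator
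\[
 \mathcal A_vf(g)=\int_{\cO_v}\psi_v(-n_0b)f(g\,n(b)a(\ell))\,db .
\]
Let $g_2\in\GL_2(\A_f)$ have component $a(\ell^{-1})$ at each $v\mid\ell\mid N_2$, and component $1$ elsewhere. We put
\[
 \Phi=\prod_{v\mid N_1}\mathcal A_v\,\varphi_0,\qquad\varphi(g)=\Phi(gg_2).
\]
The form $\varphi$ is invariant under the principal congruence subgroup of level $N$ at the places above $N$. Its Whittaker function at $a(y)$ has local factor
\begin{equation}\label{kir}
 1_{n_0+\cO_v}(y)\quad(v\mid N_1),\qquad W_v(a(y/\ell))\quad(v\mid N_2).
\end{equation}

\begin{lemma}\label{lem:upper}
If $C$ is large enough, then $\Phi(x)\ll L^{-r-2}$ whenever $\Ht(x)\le N_1^d/X$.
\end{lemma}
\begin{proof}
Let $\cT_v$ be the operator which averages over the $\ell+1$ neighbours in the tree at $v$, and let $\cT_M=\prod_{v\mid M}\cT_v$. Let $\epsilon=L^{-r-2}$. Factor $N_1=N_0M_1M_2$, where $\epsilon^{-3}\le N_0\le L^2\epsilon^{-3}$ and $M_1$ is chosen below. Let $f=|\prod_{v\mid N_0}\mathcal A_v\varphi_0|$. Since $\prod_{\ell\in P}(1+\ell^{-1/2})\ll1$, we have
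\[
 |\Phi|\ll\cT_{M_2}\cT_{M_1}f .
\]
The function $f$ lives on $\PGL_2(F)\backslash\PGL_2(\A)$. It is bounded and Lipschitz at infinity, uniformly in $L$. Computing the norm in the Kirillov model by \eqref{kir} gives $\|f\|_2\ll N_0^{-1/2}$.

Write $f=f'+f''$, where $f'$ is the projection to the one-dimensional representations. Only $O(N_0^{1/6})$ quadratic characters can occur, so $f'\ll N_0^{-1/3}\le\epsilon$. On the orthogonal complement $\|\cT_v\|\le2\ell^{-1/4}\le\ell^{-1/5}$ by \cite{GJ}.

Now average $\cT_{M_1}f$ over a neighbourhood of $x$ which has radius $\epsilon$ at infinity and is a coset of the level of $f$ at the finite places. By reduction theory its volume is $\gg(N_0\Ht(x)/\epsilon)^{-A}$, for a constant $A$. Cauchy--Schwarz gives
\[
 \cT_{M_1}f(x)\ll\epsilon+M_1^{-1/5}(N_0\Ht(x)/\epsilon)^A .
\]
Let $Y=L^{4r+12}$, and choose $M_1=L^{O(1)}$ so that the last term is at most $\epsilon$ when $\Ht(x)\le Y$. As $f$ is bounded, we obtain everywhere
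\begin{equation}\label{step1}
 \cT_{M_1}f\ll\epsilon+(\Ht/Y)^{1/4}.
\end{equation}

If $\Ht(x)>\ell$, then by \eqref{uniq} one neighbour of $x$ has height $\ell\Ht(x)$ and the others have height $\Ht(x)/\ell$. If $\Ht(x)\le\ell$, then all neighbours have height at most $\ell^2$. Hence
\[
 \cT_v\Ht^{1/4}\le\ell^{-1/4}(1+\ell^{-1/2})\Ht^{1/4}+\ell^{1/2}.
\]
Iterating, $\cT_{M_2}\Ht^{1/4}\ll(\Ht/M_2^d)^{1/4}+L^{1/2}$. Take $C$ so large that $X\ge(N_0M_1)^d$. Then $\Ht(x)\le M_2^d$ in the range of the lemma, and \eqref{step1} gives $\Phi(x)\ll\epsilon+LY^{-1/4}\ll\epsilon$.
\end{proof}

\begin{lemma}\label{lem:main}
Let $t\in T(\A)$ satisfy $H(t)\ll X$ and $t_v\equiv1\bmod\ell$ for all $v\mid\ell\mid N$. Then
\[
 \varphi(t)\beta^{-1}(t)=W_\infty(a(n_0)t_\infty)\beta^{-1}(t_\infty)\,w(t_f)+O(1/N_1).
\]
\end{lemma}
\begin{proof}
We may assume that $t_v=1$ for $v\mid N$. In the Fourier expansion of $\varphi(t)$, the term $n=n_0$ is the stated main term, by \eqref{kir} and the choice of $m_0$.

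For any nonzero term, \eqref{kir} shows that $n/n_0-1$ is divisible by $N_1$ at the places above $N_1$ and integral at the places above $N_2$. At the other finite places $|n|_v\le C'_vH_v(t)$, where $C'_v=1$ for $v\notin S$. Hence $n/n_0-1\in N_1e^{-1}\cO_F$ for an integer $1\le e\ll X$. The finite Whittaker factors are bounded. By \eqref{whit} the archimedean factor is $\ll_A(X^{-O(1)}\max_{v\mid\infty}|n|_v)^{-A}$. Since $N_1$ exceeds every fixed power of $X$, the terms with $n\neq n_0$ sum to $O(1/N_1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

Take $t_0$ as in Lemma \ref{lem:pars}, and consider
\begin{equation}\label{per}
 \mathcal P=\int_{T_\infty/U_L}(\varphi\beta^{-1})(tt_0)\,dt .
\end{equation}
It suffices to show that $\mathcal P\neq0$ for large $L$. The theorem then follows by Fourier expansion in $t_0$ on a finite ring class group.

By Lemma \ref{lem:upper}, the points with $\Ht(tt_0g_2)\le N_1^d/X$ contribute $O(L^{-2})$. At any other point, by \eqref{uniq}, there is a unique $\alpha\in T(F)$ with
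\begin{equation}\label{high}
 h(\alpha tt_0g_2)>N_1^d/X .
\end{equation}
For $v\mid\ell\mid N_2$, the ray from the origin of the tree to the cusp leaves the apartment of $T$ at once, through the vertex $a(\ell^{-1})$. Therefore $h_v(\alpha a(\ell^{-1}))$ equals $\ell$ if $\alpha\equiv1$ at $v$, and equals $\ell^{-1}H_v(\alpha)^{-1}$ otherwise. So \eqref{high} implies
\[
 H(\alpha tt_0)\prod_{\ell\mid N_2,\ \alpha\not\equiv1\bmod\ell}\ell^2\ll X .
\]
It follows that $\alpha$ is small and that the product has $O(\log L)$ factors. By Lemma \ref{lem:N}(b), $\alpha\in\Lambda$, and so Lemma \ref{lem:main} applies to $\alpha tt_0$. Conversely, if $\alpha\in\Lambda$ and \eqref{high} fails, then $H(\alpha tt_0)\gg X$.

We now unfold the integral over pairs $(\alpha,t)$ satisfying \eqref{high}, and then drop this condition. The kernel of $\Lambda/U_L\to\bar\Lambda$ has order $e_L$ with $1\le e_L\ll L^r$. By \eqref{whit}, \eqref{wb} and \eqref{sumH}, dropping the condition costs $X^{-1/12}L^{r+o(1)}$, which is $O(L^{-2})$ for $C$ large. Thus
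\[
 \mathcal P=e_L\,\mathcal F(t_0)\int_{T_\infty}W_\infty(a(n_0)t)\beta^{-1}(t)\,dt+O(L^{-2}).
\]
As $L\to\infty$ we have $n_0\to1$, so the integral tends to $I\neq0$. Since $|\mathcal F(t_0)|\ge L^{-o(1)}$, we conclude that $\mathcal P\ne0$. \qed

%--------------------------------------------------------
\section{Theta classes}\label{sec:theta}

In this section we construct the class $\Theta$, and we study it over $\C$ and modulo $p^n$. We write $\A^p$ for the finite adeles of $F$ away from $p$, and $F_p=F\otimes\Q_p$.

\subsection{The Weil representation}

Let $V$ be the space $E$ with the quadratic form $c\Nm$. Here $c\in F^\times$ is positive at the real places which do not split in $E$. Let $\eta$ be the quadratic character of $E/F$. The group
\[
 G=\{(g,t)\in\GL_2\times E^\times:\det g=\Nm t\}
\]
acts on the symplectic space $W=F^2\otimes_FV$ by $g\otimes\bar t^{\,-1}$. Over each completion it acts on Schwartz functions by the Weil representation $\omega$ \cite{We,JL}. We normalize the action of the similitudes by
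\[
 \omega(\diag(1,\Nm t),t)\phi(x)=\phi(t^{-1}x).
\]
Then $|\det g|^{-1/2}\omega(g,t)$ is unitary, and the centre acts by $\omega(z,z)=\eta(z)|z|$. The distribution $\theta(\phi)=\sum_{x\in V}\phi(x)$ is invariant under $G(F)$. Away from $p$, the representation is defined over $\Z_{(p)}$ with the roots of unity of order prime to $p$ adjoined.

Let $G_B$ be the group obtained by replacing $\GL_2$ and $\det$ with $B^\times$ and $\Nrd$.

\subsection{The class $\Theta$}

Let $\cE$ be an elliptic curve with complex multiplication by $\cO_k$ and good reduction over $\cO$. We take $\cO$ to be a discrete valuation ring finite over $W(\Fp)$, and we embed it in $\C$. Let $\cO_n=\cO/p^n$.

The reduction of $\cE$ is supersingular. By Drinfeld's rigidity lemma \cite[\S1.1]{Katz}, $\End(\cE_{\cO_n})$ is an order in $D$. A symplectic basis of $H_1(\cE(\C),\Z)$ gives an embedding $k\subset M_2(\Q)$. Through the Tate module it also gives an identification $G_B(\A^p)=G(\A^p)$, and the two are compatible on $Fk$.

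Let $\mathfrak a\subset\cO_E$ be a nonzero ideal on which $b(x,y)=\frac12\Tr_{E/\Q}(cx\bar y)$ is integral, and let $A=\cE\otimes_\Z\mathfrak a$. The form $b$ and the principal polarization of $\cE$ define an isogeny $\lambda:A\to A^\vee$. Let $\cL$ be the pullback of the Poincar\'e bundle by $(1,\lambda)$. It is symmetric, rigidified and nondegenerate. Its index $q$ is the number of negative eigenvalues of $b$, so
\[
 q=2r_2+\#\{\text{real places of $F$ split in $E$}\}.
\]
By \cite[\S16]{Mu}, $H^i(A,\cL)$ vanishes for $i\neq q$, while $H^q(A,\cL)$ is free and compatible with base change.

Let $R$ be one of $\cO$, $\cO_n$ and $\C$. Let $\widehat A_R$ be the inverse limit of $A_R$ under multiplication by integers prime to $p$, and let $\mathcal S_R=H^q(\widehat A_R,\cL)$. Let $\Gamma_R$ be the group of $(g,t)\in G_B(F)$ such that
\[
 g\in(\End(\cE_R)\otimes\cO_F\otimes\Z_{(p)})^\times,\qquad t\in(\cO_E\otimes\Z_{(p)})^\times,
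\]
and $t$ is totally positive. Through $g\otimes\bar t^{\,-1}$ it acts on $\widehat A_R$, preserving $\lambda$. The action lifts uniquely to the rigidified bundle $\cL$. Restriction to the origin is then a morphism $\mathcal S_R[-q]\cong R\Gamma(\widehat A_R,\cL)\to R$ in the derived category of $\Gamma_R$-modules. It defines
\[
 \Theta\in\Ext^q_{R[\Gamma_R]}(\mathcal S_R,R).
\]
In particular $\Theta$ gives a linear form on $H_q(\Gamma,\mathcal S_R)$ for every $\Gamma\subset\Gamma_R$. It is compatible with the base changes $\cO\to\cO_n$ and $\cO\to\C$.

The theta groups of the tower form an extension of $W(\A^p)$ which acts on $\mathcal S_R$. As $\cL$ is symmetric, this extension has a canonical section, defined using the involution $-1$ \cite[\S4]{MNN}. Hence the Heisenberg group of $W(\A^p)$ acts on $\mathcal S_R$, compatibly with $\Gamma_R$. Only roots of unity of order prime to $p$ are involved, so the Stone--von Neumann theorem holds over $R$. It gives
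\begin{equation}\label{svn}
 \mathcal S_R=\sS(V(\A^p),R)\otimes_R\cM_R,\qquad \gamma=\omega^p(\gamma)\otimes\sigma(\gamma)\quad(\gamma\in\Gamma_R),
\end{equation}
for a representation $\sigma$ of $\Gamma_R$ on $\cM_R$. The module $\cM_R$ consists of the invariants of a self-dual lattice. It is thus a direct summand of the cohomology at a finite level, so it is finite free and compatible with base change.

\subsection{The complex fibre}

Over $\C$, the smooth sections of $\cL$ on the tower are the theta functions on the Heisenberg group attached to
\[
 \phi\in\sS(V_\infty)\otimes\sS(V_p)^{\mathfrak a}\otimes\sS(V(\A^p))
\]
\cite{We}. Here $\sS(V_p)^{\mathfrak a}$ is the finite-dimensional space of invariants under the lattice $\Z_p^2\otimes\mathfrak a$. Every element of $\sS(V_p)$ lies in it once $\mathfrak a$ is divisible enough by $p$. This description fixes the additive character implicit in $\omega$.

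Under this description $\Gamma_\C$ acts by $\omega$, and evaluation at the origin is $\theta$. The Dolbeault complex is $\mathcal K\otimes\sS(V_p)^{\mathfrak a}\otimes\sS(V(\A^p))$, where $\mathcal K$ is the Koszul complex of $W_\infty^{0,1}$ acting on $\mathcal K^0=\sS(V_\infty)$.

\begin{lemma}\label{lem:mu}
The cohomology of $\mathcal K$ is a line $\mathfrak l$ in degree $q$. An element $(g,t)\in G(F_\infty)$, with $g\in(k\otimes F_\infty)^\times$ and $t$ totally positive, acts on $\mathfrak l$ by $\mu(g)$. Here $\mu$ is the norm from $k\otimes F$ to $k$, followed by one of the two embeddings of $k$ in $\C$, and it does not depend on $c$. Consequently
\[
 \cM_\C=\mathfrak l\otimes\sS(V_p)^{\mathfrak a},\qquad\sigma(g,t)=\mu(g)\,\omega_p(g,t).
\]
The same holds for any elliptic curve with complex multiplication.
\end{lemma}
\begin{proof}
The hermitian space $W_\infty=\Lie A_\C$ is the direct sum of complex lines indexed by the embeddings of $E$. The lines above a real place of $F$ which does not split in $E$ are positive. The others pair up into $q$ hyperbolic planes. The complex $\mathcal K$ is the completed tensor product of the corresponding complexes.

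For a positive line, the complex is given by the annihilation operator on $\sS(\R)$. Its cohomology is spanned by the Gaussian, in degree $0$.

For a hyperbolic plane we use the Schr\"odinger model $\sS(\C)$ on one of the two isotropic lines. The two operators are then $z$ and $\partial_{\bar z}$. The first is injective with cokernel $\C[[\bar z]]$, on which the second is surjective with kernel $\C$. So the cohomology is a line in degree $1$. A cocycle is a pair $(\kappa_1,\kappa_2)$ with $\partial_{\bar z}\kappa_1=z\kappa_2$, and its class is determined by $\kappa_1(0)$. The diagonal torus $\C^\times$ acts unitarily by $\phi\mapsto|a|\phi(az)$, and hence on the cohomology by $|a|/a$.

The double cover of the unitary group of $W_\infty$ acts on $\mathfrak l$ by a character, which is necessarily a power of $\det^{1/2}$. The computation above shows that it is $\det^{\pm1/2}$, with a sign depending only on conventions. The determinant of $g\otimes\bar t^{\,-1}$ on $W_\infty$ is $(\mu(g)/|\mu(g)|)^{\pm2}$, and the elements under consideration form a connected group. The normalizing factor $|\det g|_\infty^{1/2}$ equals $|\mu(g)|$. This proves the lemma.
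\end{proof}

Let $T_k$ and $T_E$ be the norm-one tori of $Fk/F$ and $E/F$. Let $\mathbb T_\infty$ be the identity component of $(T_k\times T_E)(F_\infty)\subset G(F_\infty)$. It acts on the lines above, and this action is an isogeny onto a product of $(\C^\times)^q$ and a compact torus.

Let $\mathcal U\subset\mathbb T_\infty$ be a torsion-free subgroup of finite index in the units of $T_k\times T_E$, with $\mu|_{\mathcal U}=1$. It is a cocompact lattice of rank $q$. We denote its fundamental class by $[\mathcal U]$, and we fix a generator of $\mathfrak l$.

\begin{proposition}\label{prp:pair}
Let $\phi_f\in\sS(V_p)^{\mathfrak a}\otimes\sS(V(\A^p))$ be fixed by $\mathcal U$. Suppose that the distribution
\[
 \theta^\mu(\phi_\infty)=\int_{\mathbb T_\infty/\mathcal U}\theta(\omega(a)\phi_\infty\otimes\phi_f)\,\mu^{-1}(a)\,da
\]
is not zero. Then $\Theta([\mathcal U]\otimes\phi_f)\ne0$.
\end{proposition}
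\begin{proof}
The map $\mathfrak l[-q]\cong\mathcal K\to\mathcal K^0$ sends $[\mathcal U]$ to an element $\phi_{\mathcal U}\in H_0(\mathcal U,\sS(V_\infty))$. By definition $\Theta([\mathcal U]\otimes\phi_f)=\theta(\phi_{\mathcal U}\otimes\phi_f)$. Since $\mathbb T_\infty$ acts on $\mathcal K$ and commutes with $\mathcal U$, it acts on $\phi_{\mathcal U}$ by $\mu$. With $da$ of mass one, we therefore have
\[
 \Theta([\mathcal U]\otimes\phi_f)=\theta^\mu(\phi_{\mathcal U}).
\]

Twist the action by $\mu^{-1}$, so that it is trivial on the cohomology of each factor. For a positive line, the invariant distributions are the multiples of the projection to the Gaussian. For a hyperbolic plane the action becomes $\phi\mapsto a\,\phi(az)$. By Tate's local uniqueness theorem, the invariant distributions are the multiples of $C(\phi)=\int_\C\phi(z)\bar z^{-1}\,d^2z$. So $\theta^\mu$ is a nonzero multiple of the tensor product of these distributions.

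Its value on $\phi_{\mathcal U}$ is, up to a nonzero constant, the value on $[\mathcal U]$ of a cup product of $q$ classes in $H^1(\C^\times,\C)$, one for each plane. To compute such a class, take the cocycle $\kappa=(e^{-|z|^2},-e^{-|z|^2})$. Then $a\kappa-\kappa$ is the coboundary of $\phi_a=(e^{-|az|^2}-e^{-|z|^2})/z$, and
\[
 C(\phi_a)=\int_\C\bigl(e^{-|az|^2}-e^{-|z|^2}\bigr)\frac{d^2z}{|z|^2}=-2\pi\log|a| .
\]
The cup product is thus a nonzero multiple of the regulator of $\mathcal U$.
\end{proof}

\subsection{Reduction modulo $p^n$}

The group $\Gamma_{\cO_n}$ contains every $(g,t)\in G_B(F)$ which is close enough to $1$ at $p$ and has $t$ totally positive. To obtain classes on congruence manifolds, we must control $\sigma$ on these elements.

\begin{proposition}\label{prp:cong}
For every $n$ there is a neighbourhood of $1$ in $G_B(F_p)$ such that $\sigma(\gamma)$ is the identity on $\cM_{\cO_n}$ for all $\gamma\in\Gamma_{\cO_n}$ in this neighbourhood.
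\end{proposition}
\begin{proof}
We first treat elements $(g,1)$. Those in $\Gamma_{\cO_n}$ form an $S$-arithmetic subgroup of $B^1$, where $S$ is the set of all places not above $p$. The group $\GL(\cM_{\cO_n})$ is torsion, so the kernel of $\sigma$ on this subgroup is a noncentral normal subgroup. It has finite index by Margulis' normal subgroup theorem \cite[Ch.~VIII]{Mar}.

Prasad and Rapinchuk prove that the $S$-congruence kernel is trivial when $S$ is cofinite and contains no anisotropic finite place, provided that the Margulis--Platonov conjecture holds \cite[Introduction]{PR}. That conjecture is known for $B^1$ \cite[Ch.~9]{PlR}. Hence $\sigma(g,1)=1$ for all $g$ close to $1$ at $p$.

It is now enough to find, for each totally positive $t$ close to $1$ at $p$, one element $(g_1,t)$ with $g_1$ close to $1$ and $\sigma(g_1,t)=1$. We will choose it so that it lifts to characteristic zero. Let $a=\Nm t$. Then $a$ is totally positive, and it has a square root in $F_p$ close to $1$. Write $k=\Q(i)$ with $i\in\cO_k$ and $i^2=-\delta$.

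Consider the torus over $\Q$ of elements of $F[Y]/(Y^2-a)$ whose norm to $F$ is rational. It is quasi-trivial over $\Q_p$. So the quasi-trivial cover in a flasque resolution is surjective on $\Q_p$-points and on $\R$-points, and weak approximation holds at $\{p,\infty\}$ \cite{CTS}. Hence there is a rational $\delta_1>0$, arbitrarily close to $\delta$ at $p$, such that $-\delta_1$ is a norm from $F[Y]/(Y^2-a)$.

The conic $x^2+\delta_1y^2=a$ then has points over $F$, and we choose one close to $(\sqrt a,0)$ at $p$. The field $\Q(\sqrt{-\delta_1})$ embeds in $D$. By weak approximation on a conic, there is $i_1\in D$ with $i_1^2=-\delta_1$ which is arbitrarily close to $i$ at $p$. Let $g_1=x+yi_1$. It has reduced norm $a$, and it is close to $1$ at $p$.

We can write $i_1=e\,uiu^{-1}$ with $e\in\Z_p^\times$ and $u\in D_p^\times$ so close to $1$ that it is an automorphism of $\cE_{\cO_n}[p^\infty]$. By the Serre--Tate theorem \cite[\S1.2]{Katz}, there is a lift $\cE_1$ of $\cE_{\cO_n}$ to $\cO$ whose $p$-divisible group is $\cE[p^\infty]$, with the identification over $\cO_n$ twisted by $u$. Then $i_1\in\End(\cE_1)\otimes\Z_{(p)}$, so $(g_1,t)$ acts on the tower of $\cE_1\otimes\mathfrak a$ over $\cO$.

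Symplectic bases for $\cE(\C)$ and $\cE_1(\C)$ give trivializations of the prime-to-$p$ Tate module which differ by an element of $\SL_2$. This changes $\sigma$ only by conjugation. We may therefore compute $\sigma(g_1,t)$ by applying Lemma \ref{lem:mu} to $\cE_1$. The space $\sS(V_p)^{\mathfrak a}$ does not depend on $\cE_1$, and it is fixed by a principal congruence subgroup of $G(F_p)$. So if $t$ is close enough to $1$, uniformly in the choices above, then $\sigma(g_1,t)$ is the scalar $\mu(g_1)$, and $\mu(g_1)\equiv1\bmod p^n$.
\end{proof}

%--------------------------------------------------------
\section{Hecke eigenclasses}\label{sec:eig}

In this section we prove Theorems \ref{thm:A} and \ref{thm:B}. Let $\rho$ be induced from the finite order Hecke character $\chi$ of $E$. We normalize class field theory so that uniformizers correspond to $\Frob_v$, and we enlarge $\cO$ so that it contains the values of $\chi$.

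\subsection{The number $\vartheta$}

Let $\pi$ be the cuspidal representation attached to $\chi$ \cite[\S12]{JL}. It is tempered. Its archimedean components are induced from $(1,1)$ at complex places and, as $\rho$ is odd, from $(1,\mathrm{sgn})$ at real places.

The character $\mu/|\mu|$ of $(k\otimes F_\infty)^\times$ has finite order on units, and it agrees on $F_\infty^\times$ with the central character of $\pi$. By Chevalley's theorem \cite{Ch}, it is the infinity type of a Hecke character $\beta$ of $Fk$ which extends the central character. We apply Theorem \ref{thm:C} with $F'=Fk$. It gives $\varphi\in\pi$, and a subgroup $U_k$ of finite index in the units of $T_k$, with
\begin{equation}\label{nonv}
 \int_{T_k(F_\infty)/U_k}\varphi(a)\mu^{-1}(a)\,da\neq0.
\end{equation}
We are free to shrink $U_k$, and by continuity we may take $\varphi$ to be finite under the maximal compact subgroup.

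The restriction of $\varphi$ to $\SL_2(\A)$ is a finite sum of theta lifts
\begin{equation}\label{lift}
 g\mapsto\int_{T_E(F)\backslash T_E(\A)}\theta(\omega(g,h)\phi)\chi(h)\,dh
\end{equation}
from the spaces $(E,c\Nm)$, $c\in F^\times$ \cite[\S12]{JL}, \cite{LL}. Hence one such lift satisfies \eqref{nonv}. We may take $\phi=\phi_\infty\otimes\phi_p\otimes\phi^p$, where $\phi^p$ is the indicator function of a coset of a lattice.

Let $v$ be a real place which does not split in $E$. The weights of $T_k(F_v)$ in the Weil representation all have one sign, which changes with the sign of $c$. By Lemma \ref{lem:mu}, the weight $\mu$ occurs when $c>0$. So \eqref{nonv} forces $c>0$ at all such places, as assumed in Section \ref{sec:theta}. We choose $\mathfrak a$ so that $\phi_p\in\sS(V_p)^{\mathfrak a}$.

Let $S$ be a finite set of places containing those above $p$, outside which all the data are unramified and $\phi_v$ is the indicator function of $\cO_E\otimes\cO_v$. Choose compact open subgroups $K^p\subset\GL_2(\A^p)$ and $K_E\subset(E\otimes\A^p)^\times$, maximal outside $S$. We require that both are neat, that $\chi|_{K_E}=1$, that $\det K^p\subset\Nm K_E$, and that
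\[
 \widetilde K=G(\A^p)\cap(K^p\times K_E)
\]
fixes $\phi^p$.

Choose a compact open subgroup of $T_E(F_p)$ which acts trivially on $\sS(V_p)^{\mathfrak a}$ and lies in the kernel of $\chi$. Let $\Gamma_E$ be the group of totally positive elements of $T_E(F)$ in this subgroup, and let $U_E=\Gamma_E\cap K_E$. Shrink $U_k$ so that it lies in $K^p$, acts trivially on $\sS(V_p)^{\mathfrak a}$, and is killed by $\mu$. By Lemma \ref{lem:mu}, both $U_k$ and $\Gamma_E$ act trivially on $\cM_\cO$.

For $\mathfrak m\in\cM_\C$ let
\begin{equation}\label{vt}
 \vartheta(\mathfrak m)=\sum_h\chi(h)\,\Theta\bigl([U_k\times U_E]\otimes\omega(1,h)\phi^p\otimes\mathfrak m\bigr),
\end{equation}
where $h$ runs over representatives for the finite set $\Gamma_E\backslash T_E(\A^p)/(T_E(\A^p)\cap K_E)$. By weak approximation, the sum over $h$ and the integral over $T_E(F_\infty)^0/U_E$ combine to a positive multiple of the integral in \eqref{lift}. Hence \eqref{nonv} and Proposition \ref{prp:pair} show that $\vartheta(\mathfrak m)$ is not identically zero. We fix $\mathfrak m\in\cM_\cO$ with $\vartheta:=\vartheta(\mathfrak m)\neq0$. Then $\vartheta\in\cO$.

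\subsection{The classes $c_n$}

Fix $n$, and let $j$ be large. Congruences in $B$ are taken in $\cO_D\otimes\cO_F\otimes\Z_p$, for $\cO_D$ the endomorphism ring of the special fibre. Let $\Gamma(j)$ consist of the $(g,t)\in G_B(F)$ with $g\equiv1\bmod p^{j+1}$, $t\equiv1\bmod p^j$ and $t$ totally positive. Put
\[
 \widetilde\Gamma=U_k\,\Gamma_E\,\Gamma(j)\subset\Gamma_{\cO_n},\qquad K_p=U_k\cdot\{g\in(B\otimes\Q_p)^\times:g\equiv1\bmod p^{j+1}\}.
\]
It is essential that $U_k$ and $\Gamma_E$ do not depend on $n$. By Proposition \ref{prp:cong}, $\sigma$ is trivial on $\widetilde\Gamma$ modulo $p^n$. Also, the prime-to-$p$ finite part of $\chi$ is trivial on $\widetilde\Gamma$.

Let $\mathcal G\subset\GL_2(\A^p)$ be the image of $G(\A^p)$, and let $\Gamma=B^\times\cap K_p\cap\mathcal G$. For $g\in\Gamma$, the reduced norm is a local norm from $E$ everywhere, and hence a global norm. Together with weak approximation for $T_E$, this gives an exact sequence
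\[
 1\to\Gamma_E\to\widetilde\Gamma\to\Gamma\to1 .
\]
Let $\mathcal X$ and $\widetilde{\mathcal X}$ be the quotients of $B_\infty^\times$ and $G_B(F_\infty)^0$ by maximal compact subgroups, and let
\[
 \widetilde Y=\widetilde\Gamma\backslash(\widetilde{\mathcal X}\times G(\A^p)/\widetilde K),\qquad Y^+=\Gamma\backslash(\mathcal X\times\mathcal G/K^p).
\]
By weak approximation at $p$, $Y^+$ is a union of components of $Y_{K^pK_p}$. The map $\widetilde Y\to Y^+$ is an oriented fibre bundle. Its fibre is a union of tori of dimension $q-r_2$ with fundamental group $U_E$, indexed by the $h$ in \eqref{vt}.

Let $\phi\in\sS(V(\A^p),\cO)$ be fixed by $\widetilde K$. By \eqref{svn}, the map
\[
 \cO_n[G(\A^p)/\widetilde K]\to\mathcal S_{\cO_n},\qquad(g,t)\mapsto\chi(t)\,\omega(g,t)\phi\otimes\mathfrak m
\]
is $\widetilde\Gamma$-equivariant. The pullback of $\Theta$ along it is a class in $H^q(\widetilde Y,\cO_n)$. We integrate this class over the fibres and extend it by zero, obtaining
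\[
 c(\phi)\in H^{r_2}(Y_{K^pK_p},\cO_n).
\]
Let $c_n=c(\phi^p)$. The preimage of the cycle $[U_k]$ in $\widetilde Y$ is a union of tori with fundamental group $U_k\times U_E$. So by \eqref{vt} and base change, with suitable orientations,
\begin{equation}\label{val}
 \langle c_n,[U_k]\rangle\equiv\vartheta\bmod p^n.
\end{equation}

\subsection{Proof of Theorem \ref{thm:B}}

It remains to verify \eqref{att} for $v\notin S$. The construction makes sense for any tame level whose determinant lies in $\Nm K_E$, and the fibre does not depend on this level. It therefore commutes with restrictions and traces between such levels. Moreover, translation by $g\in\mathcal G$ takes $c(\phi)$ to $c(\chi(t)\omega(g,t)\phi)$, for any $t$ with $\Nm t=\det g$. In particular
\begin{equation}\label{cen}
 c(\omega(1,h)\phi)=\chi(h)^{-1}c(\phi),\qquad h\in T_E(\A^p).
\end{equation}

Let $\varpi$ be a uniformizer at $v$. Taking $g=t=\varpi$ gives $\N v\cdot S_vc_n=\eta(\varpi)\chi(\varpi)c_n$, which is the second relation in \eqref{att}. For the first, let $g_0=a(\varpi)$ and write the double coset of $g_0$ as $\bigsqcup_ig_i\GL_2(\cO_v)$, with $\det g_i=\varpi$.

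Suppose that $v$ splits in $E$. A partial Fourier transform identifies the local Weil representation with $\sS(F_v^2)$, where
\[
 \omega(g,(t_1,t_2))\phi(x)=|t_1|\,\phi(t_2^{-1}xg),\qquad\phi_v=1_{\cO_v^2}.
\]
Summing over the lattices which contain $\cO_v^2$ with index $\N v$, we find
\[
 \sum_i\omega(g_i,(\varpi,1))\phi_v=\phi_v+\N v^{-1}1_{\varpi^{-1}\cO_v^2}=\phi_v+\omega(1,(\varpi,\varpi^{-1}))\phi_v .
\]
By \eqref{cen}, $T_vc_n=(\chi(\varpi,1)+\chi(1,\varpi))c_n$, as required.

Suppose that $v$ is inert in $E$. The class $T_vc_n$ is supported on the components $Y^+g_0^{-1}$. Translation by $g_0$ identifies it with $c(\phi')$ at the level $g_0^{-1}K^pg_0$, where $\phi'=\sum_i\omega(g_0^{-1}g_i,1)\phi^p$. The component of $\phi'$ at $v$ is fixed by $g_0^{-1}\SL_2(\cO_v)g_0$. Invariance under the two unipotent subgroups shows that, of this function and its Fourier transform, one is supported where $v(\Nm x)\ge1$ and the other where $v(\Nm x)\ge-1$. These sets are $\varpi\cO_{E_v}$ and $\cO_{E_v}$, so $\phi'=0$. Thus $T_vc_n=0$, as required. Together with \eqref{val}, this proves the theorem. \qed

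\subsection{Proof of Theorem \ref{thm:A}}

Write $\bar\rho$ as the induction of a character $\bar\chi$, and let $\chi$ be its Teichm\"uller lift. If $p$ is odd, the induction $\rho$ of $\chi$ is odd. If $p=2$, we multiply $\chi$ by a quadratic character with suitable signs at the real places, which makes $\rho$ odd and does not change its reduction. In both cases $\rho$ is irreducible because $\bar\rho$ is.

Apply Theorem \ref{thm:B} with $p^n\nmid\vartheta$. Then $c_n\neq0$, so the maximal ideal of the Hecke algebra attached to $\bar\rho$ lies in the support of $H^{r_2}(Y_K,\cO_n)$. The coefficients have a finite filtration with graded pieces $\Fp$. Hence this ideal lies in the support of $H^{r_2}(Y_K,\Fp)$. That space is finite-dimensional, so it contains an eigenclass attached to $\bar\rho$. \qed

%--------------------------------------------------------
\section{Example}

In this section we illustrate Theorem \ref{thm:A} over a field which is neither totally real nor CM. Let $F=\Q(\tau)$ with $\tau^3=2$, and let
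\[
 f(X)=X^3+\tau X+\tau .
\]
This is an Eisenstein polynomial at the prime $(\tau)$. Its discriminant is $-\tau^2(27+4\tau)$, which is negative at the real place. Its splitting field therefore has group $S_3$, and the $2$-dimensional representation $\rho$ of this group is odd. It is induced from $E=F(\sqrt{-27-4\tau})$, and it remains irreducible modulo every $p\neq3$.

The element $27+4\tau$ has norm $11\cdot1801$. So $E$ is ramified at exactly one of the two primes of $F$ above $11$, and it is not the compositum of $F$ with a quadratic field. It follows that $E$ contains no CM field. By the theorem of Artin and Weil, every algebraic Hecke character of $E$ is a power of the norm times a character of finite order. Hence no cohomological automorphic form is induced from $E$.

Nevertheless, Theorem \ref{thm:A} and Remark \ref{rem:lk} give, for every $p\ne3$, a closed arithmetic hyperbolic $3$-fold $M$ defined over $F$ and a nonzero class in $H^1(M,\mathbb F_p)$ on which almost every $T_v$ acts by
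\[
 \#\{x\in\cO_F/v:f(x)=0\}-1 .
\]

\end{document}
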